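\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{definition}[lemma]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Quasi-isometric classification and rigidity for a class of solvable groups of infinite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify up to quasi-isometry all finitely generated abelian-by-cyclic groups of infinite torsion-free rank, and we show that every group quasi-isometric to one of them is elementary amenable. Both results come from a theorem about a larger class of abelian-by-abelian groups: every quasi-isometry between two of them respects height up to a bounded error.
\end{abstract}

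\tableofcontents

\section{Introduction}

We call $\Phi:X\to Y$ a \emph{$(\kappa,C)$ quasi-isometry} if its image is $C$-dense and
\[ \kappa^{-1}\dist(x,x')-C\le \dist(\Phi x,\Phi x')\le\kappa\dist(x,x')+C \]
for all $x,x'$. We study such maps between finitely generated groups of the form
\[ 1\to M\to G\xrightarrow{\ \pi\ }\Z^d\to1,\qquad M\text{ abelian},\quad d\ge1 . \]
The map $\pi$ is the \emph{height}, and $M$ is a finitely generated module over $\Lambda=\Z[\Z^d]$.

The classification and rigidity problems for solvable groups are set out by Farb and Mosher in \cite{FM2}. In \cite{FM1} they solved both for finitely presented, non-polycyclic abelian-by-cyclic groups. Such a group is described by an integer matrix, and two are quasi-isometric exactly when some positive powers of the matrices have the same \emph{absolute Jordan form}. This is the complex Jordan form with each eigenvalue replaced by its modulus.

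Eskin, Fisher and Whyte \cite{EFW1,EFW2} treated Sol and the groups $F\wr\Z$ with $F$ finite. Peng \cite{P1,P2} extended their coarse differentiation to non-degenerate unimodular split abelian-by-abelian Lie groups; see also Dymarz \cite{Dy}. Quasi-isometric rigidity of all polycyclic groups was recently proved in \cite{O}. All these groups have finite torsion-free rank. In another direction, \cite{GT,BGT} treat wreath products under connectivity hypotheses on the base which exclude $\Z$.

Here we consider groups of infinite rank. The module $M$ may combine a part like the base group of $\Z\wr\Z$ with parts that have the geometry of Sol, of a Baumslag--Solitar group, or of a nilpotent group.

Let $G=M\rtimes\langle t\rangle$ be finitely generated and abelian-by-cyclic. Write $r$ for the rank of $M$ over $\Z[t^{\pm1}]$, and $T$ for its torsion submodule. The space $T\otimes\R$ is finite dimensional, and $t$ acts on it by an operator $A$. The torsion-free rank of $G$ is infinite exactly when $r\ge1$.

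\begin{theorem}\label{classification}
Let $G,G'$ be finitely generated abelian-by-cyclic groups of infinite torsion-free rank, with data $(r,A)$ and $(r',A')$. Then $G$ and $G'$ are quasi-isometric if and only if $A^{r'}$ has the same absolute Jordan form as $(A')^{r}$ or as $(A')^{-r}$.
\end{theorem}

Thus the ranks fix the exponents, while denominators and finite lamps leave no further invariant. For example, let $B\in SL_2(\Z)$ be hyperbolic. The groups $\Z^2\rtimes_B\Z$ are all quasi-isometric, but the quasi-isometry class of $(\Z^2\oplus\Lambda)\rtimes_B\Z$ determines $|\operatorname{tr}B|$. On the other hand, $\big(\Lambda/(5t^2-6t+5)\oplus\Lambda\big)\rtimes\Z$ is quasi-isometric to $\Z^2\times(\Z\wr\Z)$.

The other two theorems hold for the \emph{admissible} groups of Definition \ref{admissible}. These include the groups of Theorem \ref{classification}, the free metabelian groups of rank at least two, and $(\Z^n\oplus\Lambda)\rtimes\Z^d$ for every action of $\Z^d$ on $\Z^n$.

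\begin{theorem}\label{rigidity}
Let $H$ be a finitely generated group quasi-isometric to an admissible group. Then $H$ has a locally virtually nilpotent normal subgroup with virtually metabelian quotient. In particular $H$ is elementary amenable.
\end{theorem}

One cannot conclude that $H$ is virtually solvable. Dyubina \cite{D} showed that $\Z\wr\Z$ is quasi-isometric to $(\Z\times F)\wr\Z$ for every finite group $F$.

\begin{theorem}\label{height}
Let $\Phi:G\to G'$ be a $(\kappa,C)$ quasi-isometry of admissible groups. There is a quasi-isometry $\phi:\Z^d\to\Z^{d'}$ with
\[ |\pi'\Phi(g)-\phi(\pi g)|\le B\qquad\text{for all }g\in G. \]
The number $B$ and the constants of $\phi$ depend only on $G,G',\kappa,C$.
\end{theorem}

We do not settle whether every group quasi-isometric to a metabelian group is elementary amenable. The method needs infinite rank, and for $d\ge2$ it also needs a condition on the torsion submodule.

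\subsection{Proof outline}
We use the Hex theorem in place of coarse differentiation. The source contains undistorted copies of $\Z^k$ for every $k$. We color the target with a fixed number of colors, so that a long monochromatic path must change some lamp coordinate by a large amount. Only boundedly many lamps can do this at each dyadic scale. The Hex theorem joins all scales by a single path, and so height is preserved up to a logarithmic error.

Next we take two nearby points whose images differ greatly in one lamp, and move them in parallel. The difference cannot change while they move in a distant half-space. This pins down the height and makes the error bounded. The argument is a relative of the quadrilateral arguments of \cite{EFW1,P1}.

The passage from bounded height to elementary amenability through polynomial growth follows \cite{O}. We add a step, using Shalom's space of quasi-isometries \cite{S}, because $\phi$ need not be affine when $d\ge2$. For the classification we read off Jordan forms from growth rates, as in \cite{FM1}, and we build quasi-isometries digit by digit.

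\section{Preliminaries}

\subsection{Geometry of admissible groups}
Put $Q=\Z^d$, with the sup norm. We generate $G$ by lifts $t_1,\dots,t_d$ of the standard basis of $Q$ together with finitely many module generators $e_i$ of $M$. We write $|g|$ for word length and use additive notation inside $M$. For $p\in Q$ let
\[ \sigma(p)=t_1^{p_1}\cdots t_d^{p_d}. \]
Then $|\pi g|\le|g|$ and $|\sigma(p)|\le d|p|$. A \emph{$\rho$-path} is a sequence whose consecutive points are at distance at most $\rho$.

Let $T$ be the $\Lambda$-torsion submodule of $M$. The next lemma is a form of the Magnus embedding.

\begin{lemma}[Lamp coordinates]\label{lamps}
Let $r$ be the rank of $M$. There are a map $f:G\to\Lambda^r$ and a constant $K$ with the following properties. We write $f_j:G\to\Z$ for the coefficients of $f$, where $j\in Q\times\{1,\dots,r\}$, and we write $q_j\in Q$ for the first entry of $j$.
\begin{enumerate}
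\item $f(gg')=f(g)+\pi(g)f(g')$, and $f|_M$ is a module map with kernel $T$.
\item $\|f(g)-f(g')\|_1\le K\dist(g,g')$.
\item If $f_j(g)\ne f_j(g')$, then $|q_j-\pi g|\le\dist(g,g')+K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a module map $\iota:M\to\Lambda^r$ with kernel $T$, and put $f(g)=\iota(gt_1g^{-1}t_1^{-1})$. The commutator identity gives the formula in (i). On $M$ we have $f=(1-\pi t_1)\iota$, which has kernel $T$. Parts (ii) and (iii) follow by applying the formula along a geodesic.
\end{proof}

We call $j$ a \emph{lamp} and $q_j$ its \emph{position}. Define
\[ T_0=\{m\in M:\ |nm|=O(n^\epsilon)\text{ as $n\to\infty$, for every }\epsilon>0\}. \]
This is a submodule, and $M/T_0$ is torsion-free as an abelian group. By Lemma \ref{lamps}, $T_0\subset T$.

\begin{definition}\label{admissible}
The group $G$, with its height $\pi$, is \emph{admissible} if $M\neq T$ and the abelian group $T/T_0$ has finite rank. We denote this rank by $r_0$.
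\end{definition}

The second condition holds whenever $T\otimes\R$ is finite dimensional, and so it is automatic when $d=1$. It also holds when $T$ is annihilated by a Laurent polynomial with no zero on the unit torus, such as $3+x+y$. This is shown in the Appendix.

In the following lemma it is essential that the number of colors does not depend on $\rho$.

\begin{lemma}[Coloring]\label{coloring}
Let $G$ be admissible and $\rho\ge1$. There are a coloring of $G$ with $2^{d+r_0}$ colors and constants $K,K_\epsilon$ such that every monochromatic $\rho$-path $g_0,\dots,g_n$ satisfies:
\begin{enumerate}
\item $|\pi g_i-\pi g_0|\le K$ for all $i$;
\item for every $\epsilon>0$,
\[ \dist(g_0,g_n)\le K\max_{|q_j-\pi g_0|\le K}|f_j(g_n)-f_j(g_0)|+K_\epsilon(1+n)^\epsilon . \]
\end{enumerate}
\end{lemma}
\begin{proof}
Tile $Q$ by congruent cubes of side greater than $\rho$, and color them with $2^d$ colors by the parities of their coordinates. A $\rho$-path whose heights have one color stays over one cube. This gives (i).

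Choose a corner of each cube. If $\pi g$ lies in the cube with corner $q$, define $m(g)\in M$ by
\[ g=\sigma(q)\,m(g)\,\sigma(\pi g-q). \]
If $g,g'$ lie over one cube and $\dist(g,g')\le\rho$, then $m(g')-m(g)$ has bounded length. So it belongs to a fixed finite set. Let $W\le M$ be the subgroup generated by this set, with word norm $\|\cdot\|$.

The group $(W\cap T)/(W\cap T_0)$ is free abelian of rank at most $r_0$. Hence there is a homomorphism $w:W\to\Z^{r_0}$ such that $(f,w)$ has kernel $W\cap T_0$ on $W$. Splitting $W$ over this kernel gives
\begin{equation}\label{split}
|m|\le K\big(\|f(m)\|_1+|w(m)|\big)+K_\epsilon\|m\|^\epsilon\qquad(m\in W).
\end{equation}
Extend $w$ to a function on $M$ by choosing a base point in each coset of $W$. Tile $\Z^{r_0}$ by cubes so large that a single step as above cannot join two distinct cubes of the same parity. Color $g$ by the parities of the two cubes containing $\pi g$ and $w(m(g))$.

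For a monochromatic path, $m=m(g_n)-m(g_0)$ lies in $W$, with $\|m\|\le n$ and $|w(m)|$ bounded. Moreover
\[ \dist(g_0,g_n)\le|m|+O(1),\qquad f(g_n)-f(g_0)=q\cdot f(m)+O(1). \]
Since $f(W)$ is supported on a fixed finite set of lamps, (ii) follows from (\ref{split}).
\end{proof}

\subsection{Notation}
In Sections \ref{flats} and \ref{bounded} we fix a $(\kappa,C)$ quasi-isometry $\Phi:G\to G'$ of admissible groups. Primes denote data of $G'$, except that $f_j$ and $q_j$ will always refer to $G'$. We put
\[ h=\pi'\circ\Phi,\qquad F_j=f_j\circ\Phi . \]
Constants, including those implicit in $O(\cdot)$, depend only on $G,G',\kappa,C$ unless we say otherwise.

On $\Z^k$ we use the sup norm, and a \emph{path} there means a $1$-path. We use the following form of the Hex theorem.

\medskip\noindent\textbf{Hex theorem} (Gale \cite{Ga}). \emph{Give each point of $[-\ell,\ell]^k\cap\Z^k$ one of $k$ colors, indexed by the coordinates. Then for some $i$ a path of color $i$ joins the face $z_i=-\ell$ to the face $z_i=\ell$.}

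\section{Quasi-flats}\label{flats}
This section proves a weak form of Theorem \ref{height}, together with a statement about lamps that we will need to improve it.

\begin{theorem}\label{log}
\begin{enumerate}
\item For all $y\in G$ and $m\in M$, we have $|h(ym)-h(y)|=O(\log(2+|m|))$.
\item For every $N$ there is $n$ with the following property. For each $y\in G$ there are $a\in M$ with $|a|\le n$ and a lamp $j$ such that $|F_j(ya)-F_j(y)|\ge N$.
\end{enumerate}
\end{theorem}

\subsection{Large points}
Put $k=4^{d'+r_0'}+1$, and write points of $\Z^k$ as $z=(z_0,\dots,z_{k-1})$. Take $k$ distinct $Q$-translates of an element of $M\setminus T$. They define a homomorphism $a:\Z^k\to M$. Its composite with the lamp map of $G$ is injective, so $a$ is a quasi-isometric embedding into $G$ by Lemma \ref{lamps}(ii).

Fix $y\in G$ and $m\in M$, and define
\[ u(z)=\Phi(y\,a(z)),\qquad v(z)=\Phi(ym\,a(z)). \]
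These are quasi-isometric embeddings with uniform constants. Since $M$ is abelian,
\begin{equation}\label{parallel}
\dist(u(z),v(z))\le\kappa|m|+C .
\end{equation}
Both maps send paths to $\rho$-paths, for a uniform $\rho$. Apply Lemma \ref{coloring} to $G'$ and $\rho$, and color $z$ by the pair of colors of $u(z)$ and $v(z)$. We label these colors $1,\dots,k-1$.

Let $\mathcal C=\{z:|z_i|\le z_0\text{ for all }i\}$. Call $z\in\mathcal C$ \emph{large} if some monochromatic path starting at $z$ reaches distance $z_0$ from $z$.

\begin{lemma}\label{hexpath}
For every $\ell$ there is a path of large points from $0$ to a point with $z_0=\ell$, along which $z_0\le \ell$.
\end{lemma}
\begin{proof}
Map $[-\ell,\ell]^k$ to $\mathcal C$ by replacing $z_0$ with $z_0^+=\max(z_0,0)$ and truncating the other coordinates to $[-z_0^+,z_0^+]$. This map is $1$-Lipschitz. Give a point of the box color $0$ if its image is large, and otherwise the color of its image.

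Suppose a path of color $i\ge1$ crosses the box in direction $i$. Its image is monochromatic. It starts at a point with $z_i=-z_0$ and ends at a point whose $i$th coordinate is nonnegative. So the starting point is large, which is a contradiction. By the Hex theorem, color $0$ crosses in direction $0$, and the image of that crossing is the required path.
\end{proof}

\begin{lemma}\label{active}
There are $c>0$ and $\ell_0$ as follows. Let $z$ be large with $z_0\ge\ell_0$. Then a monochromatic path joins $z$ to a point $z'$ with $|z'|\le2z_0$, and some lamp $j$ satisfies
\[ |q_j-\pi'u(z)|=O(1),\qquad |f_ju(z')-f_ju(z)|\ge cz_0 . \]
The same holds for $v$, possibly with another lamp.
\end{lemma}
\begin{proof}
Stop the path when it first reaches distance $z_0$ from $z$, and erase its loops. It then has at most $(2z_0+1)^k$ steps. The distance between $u(z)$ and $u(z')$ is at least a fixed positive multiple of $z_0$, minus a constant. Apply Lemma \ref{coloring}(ii) with $\epsilon=1/(2k)$. The argument for $v$ is identical.
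\end{proof}

\subsection{Proof of Theorem \ref{log}}
We first count the lamps that can occur at one scale.

\begin{lemma}\label{count}
For $\ell$ larger than a constant, only $O(1)$ of the functions $f_ju$ oscillate by $c\ell$ or more on $[-4\ell,4\ell]^k$. The same holds for $v$.
\end{lemma}
\begin{proof}
The map $f\circ u$ is Lipschitz for the $\ell^1$ norm. So the box has a net with $O(1)$ points on which each of these functions still oscillates by at least $c\ell/2$. The values of $f\circ u$ at two net points are at $\ell^1$ distance $O(\ell)$. Each pair of net points therefore accounts for $O(1)$ lamps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{log}]
Take the path of Lemma \ref{hexpath}, with $\ell\ge\max(\ell_0,2)$. By Lemmas \ref{active} and \ref{count}, the points of the path with $2^s\le z_0<2^{s+1}$ have their heights $\pi'u(z)$ within $O(1)$ of a set of $O(1)$ positions. For small $s$ this is trivial.

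Hence all heights along the path are within $O(1)$ of a set of $O(\log\ell)$ positions. Consecutive heights differ by at most $\rho$. It follows that at the endpoint $z$,
\[ |\pi'u(z)-h(y)|=O(\log\ell),\qquad\text{and likewise}\qquad|\pi'v(z)-h(ym)|=O(\log\ell). \]

Now let $\ell$ be a large constant times $1+|m|$. Take $z'$ and $j$ from Lemma \ref{active} for $u$ and this endpoint. By (\ref{parallel}) and Lemma \ref{lamps}(ii),
\[ |f_jv(z')-f_jv(z)|\ge c\ell-O(1+|m|)>0 . \]
So $f_jv$ changes at some step of the monochromatic path from $z$ to $z'$. By Lemmas \ref{lamps}(iii) and \ref{coloring}(i), $q_j$ is within $O(1)$ of $\pi'v(z)$. It is also within $O(1)$ of $\pi'u(z)$. This proves (i).

For (ii), take $m=0$ and $\ell\ge\max(\ell_0,2N/c)$. Then $F_j(ya(z))$ and $F_j(ya(z'))$ differ by at least $2N$. One of them differs from $F_j(y)$ by at least $N$, and both $a(z)$ and $a(z')$ have length $O(\ell)$.
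\end{proof}

\section{Bounded height}\label{bounded}
We now remove the logarithm from Theorem \ref{log}.

\subsection{Straight segments}
\begin{lemma}\label{straight}
There are constants $K_1,K_2$ such that for all $y\in G$, all $p\in Q$ and all lamps $j$:
\begin{enumerate}
\item $|h(y\sigma(p))-h(y)|\ge|p|/K_1-1$;
\item $|F_j(y\sigma(p))-F_j(y)|\le K_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Phi(y\sigma(p))=\Phi(y)\,m'\sigma'(p')$ with $m'\in M'$. Then $p'=h(y\sigma(p))-h(y)$ and $|m'|=O(1+|p|)$. Apply Theorem \ref{log}(i) to a quasi-inverse of $\Phi$, at the points $\Phi(y)$ and $\Phi(y)m'$. This gives
\[ |p|\le O(\log(2+|p|))+O(1+|p'|), \]
and (i) follows.

Consider the path from $y$ spelled by the word $\sigma(p)$. Every subword has the form $\sigma(\tilde p)$. By (i), only $O(1)$ points of this path have $h$ within a given bounded distance of $q_j$. By Lemma \ref{lamps}, $F_j$ changes at only $O(1)$ steps, each time by $O(1)$.
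\end{proof}

\subsection{Proof of Theorem \ref{height}}
Let $M_+$ be the subgroup generated by the elements $q\cdot e_i$ with $q_1\ge0$, and define $M_-$ using $q_1\le0$. Then $M=M_++M_-$. The word $\sigma(q)e_i\sigma(q)^{-1}$ shows that each element of $M_+$ is spelled by a word whose prefixes all have height in the half-space $\{p_1\ge0\}$.

Fix $y$. Apply Theorem \ref{log}(ii) with $N=4K_2+1$ to obtain $a$ and $j$, with $|a|$ uniformly bounded. Put
\[ \Delta(g)=F_j(yag)-F_j(yg),\qquad\text{so that }|\Delta(1)|>4K_2 . \]
We record two facts, for $m\in M$ and $p\in Q$. First, Lemma \ref{straight}(ii) gives
\begin{equation}\label{one}
|\Delta(m\sigma(p))-\Delta(m)|\le2K_2 .
\end{equation}
Second, $yam=yma$ is at distance $|a|$ from $ym$. So Lemma \ref{lamps}(iii) gives a constant $K_3$ with
\begin{equation}\label{two}
\Delta(m)\ne0\ \Longrightarrow\ |h(ym)-q_j|\le K_3\ \text{ and }\ |h(yam)-q_j|\le K_3 .
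\end{equation}

We claim that there is a uniform integer $R$ such that
\begin{equation}\label{three}
|\Delta(g)|>2K_2\ \text{ and }\ |\pi g|\ge R\ \Longrightarrow\ \Delta(gs)=\Delta(g)
\end{equation}
whenever $s$ is a generator or the inverse of one. Write $g=m\sigma(p)$. By (\ref{one}), $\Delta(m)\ne0$. By (\ref{two}) and Lemma \ref{straight}(i), both $h(yg)$ and $h(yag)$ are at distance at least $R/K_1-1-K_3$ from $q_j$. For large $R$, Lemma \ref{lamps}(iii) shows that a single step from either point cannot change $F_j$. This proves the claim.

By (\ref{one}), $|\Delta(t_1^R)|>2K_2$. By (\ref{three}) and induction, $\Delta$ is constant along every path in the Cayley graph that starts at $t_1^R$ and stays over $\{p_1\ge R\}$. Thus
\[ \Delta(t_1^Rm_+)=\Delta(t_1^R)\qquad\text{for all }m_+\in M_+ . \]
Put $m=t_1^Rm_+t_1^{-R}$. Then $\Delta(m)\ne0$ by (\ref{one}). Applying (\ref{two}) to $m$ and to the identity gives $|h(ym)-h(y)|\le2K_3$. Hence
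\[ |h(yt_1^Rm_+)-h(yt_1^R)|=O(1). \]

The point $yt_1^R$ is arbitrary, so $h$ varies by $O(1)$ on every coset of $M_+$. The same argument with $t_1^{-R}$ applies to $M_-$. Therefore $h$ varies by $O(1)$ on every coset of $M$.

Define $\phi(p)=h(\sigma(p))$. Then $h=\phi\circ\pi+O(1)$, and $\phi$ is coarsely Lipschitz. The same construction for a quasi-inverse of $\Phi$ gives a coarse inverse of $\phi$. \qed

\section{Rigidity}
Let $H$ be quasi-isometric to an admissible group $G$. Then $H$ is amenable. We show that heights are bounded on the kernel of an isometric action of $H$ on a Euclidean space.

\subsection{The height cocycle}
Replacing $G$ by its product with a finite cyclic group, we may assume that there is an injective quasi-isometry $H\to G$. Let $X$ be the compact space of all injective $(\kappa,C)$ quasi-isometries $F:H\to G$ with $F(1)=1$, where the constants are chosen so that $X$ is nonempty. The group $H$ acts on $X$ on the right by
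\[ (Fx)(x')=F(x)^{-1}F(xx'). \]
Choose an invariant probability measure $\mu$. Let $U$ be the orthogonal representation on $L^2(X;\R^d)$ given by $(U_x\xi)(F)=\xi(Fx)$. Put
\[ b(x)(F)=\pi F(x),\qquad D(x)=\|b(x)\|_2 . \]
Then $b(xx')=b(x)+U_xb(x')$.

For $F\in X$ define a quasi-inverse $\bar F$ as follows. Fix an order on the ball of radius $C$ in $G$, with the identity first. Let $\bar F(g)$ be the element $x$ for which $g^{-1}F(x)$ lies in this ball and comes earliest. Then
\[ \bar F(F(x))=x,\qquad\overline{Fx}\,(F(x)^{-1}g)=x^{-1}\bar F(g). \]
Theorem \ref{height} applies uniformly to all the maps $F'\bar F$. It gives $|b(x)(F')|=O(1+|b(x)(F)|)$ for all $F,F'\in X$. Consequently
\begin{equation}\label{sup}
\sup_{F\in X}|\pi F(x)|=O(1+D(x)).
\end{equation}

\begin{lemma}\label{compact}
There is a compact operator $\mathcal K$ on $L^2(X;\R^d)$, commuting with $U$, such that $\|b(x)-\mathcal Kb(x)\|_2\le\epsilon D(x)+K_\epsilon$ for every $\epsilon>0$ and $x\in H$.
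\end{lemma}
\begin{proof}
Let $\Omega=\{(F,F',g)\in X\times X\times G:\bar F(g)=1\}$. The product of $\mu\times\mu$ with counting measure is finite on $\Omega$. For $\omega=(F,F',g)$ and $\gamma\in G$, put $x=\bar F(g\gamma)$ and define
\[ \omega\gamma=(Fx,\,F'x,\,F(x)^{-1}g\gamma),\qquad\eta(\gamma,\omega)=\pi F'(x). \]
This is a right action of $G$. It preserves the measure, because each $\gamma$ is a bijection which agrees piecewise with elements of $H$ on the first two coordinates. We have
\[ \eta(\gamma\gamma',\omega)=\eta(\gamma,\omega)+\eta(\gamma',\omega\gamma), \]
and $\eta$ is bounded on generators. By Theorem \ref{height}, it is uniformly bounded on $M\times\Omega$.

Define, coordinate by coordinate,
\[ \eta_0(\gamma,\omega)=\sup_{m\in M}\eta(\gamma m,\omega)-\sup_{m\in M}\eta(m,\omega). \]
This is a cocycle that differs from $\eta$ by the coboundary of a bounded function. It depends only on $\pi\gamma$ and is $M$-invariant in $\omega$. So it is a cocycle for the action of $Q$ on the $M$-invariant functions in $L^2(\Omega;\R^d)$.

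Apply the mean ergodic theorem to each basis vector of $Q$. The limits are $Q$-invariant, by the cocycle identity for two commuting elements. We obtain a bounded $G$-invariant matrix function $L$ on $\Omega$ with
\[ \|\eta_0(p,\cdot)-Lp\|_2=o(|p|). \]
Since $\eta_0(p,\omega)$ is uniformly Lipschitz in $p$, passing to finite nets gives
\[ \Big\|\sup_{|p|\le R}|\eta_0(p,\cdot)-Lp|\Big\|_2=o(R). \]

Now restrict to points $\omega=(F,F',1)$, and take $\gamma=F(x)$. Then $\eta(\gamma,\omega)=b(x)(F')$ and $\pi\gamma=b(x)(F)$. By (\ref{sup}), the function
\[ b(x)(F')-L(F,F',1)\,b(x)(F) \]
has norm at most $\epsilon D(x)+K_\epsilon$ in $L^2(X\times X)$. Let $\mathcal K$ be the Hilbert--Schmidt operator with kernel $L(F,F',1)$, integrated in $F$. The estimate follows. Finally $(F,F',1)F(x)=(Fx,F'x,1)$, so the invariance of $L$ shows that $\mathcal K$ commutes with $U$.
\end{proof}

\subsection{Proof of Theorem \ref{rigidity}}
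The space $V=\ker(1-\mathcal K)$ is finite dimensional and $U$-invariant, and $1-\mathcal K$ is bounded below on $V^\perp$. Let $\chi(x)$ be the orthogonal projection of $b(x)$ to $V$. By Lemma \ref{compact},
\[ \|b(x)-\chi(x)\|_2\le\tfrac12D(x)+O(1). \]
The formula $\xi\mapsto U_x\xi+\chi(x)$ defines an isometric action of $H$ on $V$. Let $H_1$ be its kernel. On $H_1$ we have $\chi=0$, so $D$ is bounded there. By (\ref{sup}), $\pi F$ is bounded on $H_1$ for any $F\in X$.

Let $\Gamma\le H_1$ be finitely generated. A word of length $n$ in $\Gamma$ is sent by $F$ to a $\rho$-path $g_0=1,\dots,g_n$ of bounded height, with $\rho$ depending on $\Gamma$. Write $g_i=m_i\sigma(\pi g_i)$. The differences $m_{i+1}-m_i$ lie in a fixed finite subset of the abelian group $M$. So there are only polynomially many possible endpoints. Since $F$ is injective, $\Gamma$ has polynomial growth, and it is virtually nilpotent by Gromov's theorem \cite{Gr}.

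The quotient $H/H_1$ is a finitely generated amenable subgroup of $V\rtimes O(V)$. It is virtually solvable by the Tits alternative \cite{T}. A solvable subgroup of a compact Lie group is virtually abelian, so $H/H_1$ is virtually metabelian. \qed

\section{Classification}
In this section $d=1$. We write $E_\R=E\otimes\R$ for a subgroup $E\le M$, and regard it as a subspace of $M_\R$. As $\mathbb Q[t^{\pm1}]$ is a principal ideal domain, we may fix a decomposition of modules, defined over $\mathbb Q$,
\begin{equation}\label{decomp}
M_\R=T_\R\oplus\bigoplus_{i\in\Z}t^i\R^r .
\end{equation}

The finite index subgroup $M\rtimes\langle t^n\rangle$ has data $(nr,A^n)$. Replace $t$ by $t^{r'}$ and $t'$ by $(t')^r$. It then suffices to prove Theorem \ref{classification} \emph{when $r=r'$}, with the condition that $A$ and $(A')^{\pm1}$ have the same absolute Jordan form. We are free to replace $t'$ by its inverse.

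\subsection{Invariance of the absolute Jordan form}
Let $\Phi:G\to G'$ be a quasi-isometry. By Theorem \ref{height}, after a bounded change we can write
\[ \Phi(mt^n)=\Phi_n(m)\,(t')^{\phi(n)}, \]
where $\phi$ is a quasi-isometry of $\Z$. We may assume that $\phi$ is coarsely increasing. Choose a finitely generated subgroup $E$ which generates $M$ as a module and has $E_\R\supset T_\R$. Put $M_{[a,b]}=\sum_{a\le i\le b}t^iE$. By (\ref{decomp}), its rank is $r(b-a)+O(1)$. Use the same notation in $G'$.

Paths with heights in $[a,b]$ go to paths with heights in $[\phi(a)-K,\phi(b)+K]$. So, after enlarging $K$, the map $\Phi_a$ sends $M_{[a,b]}$ into a coset of $M'_{[\phi(a)-K,\phi(b)+K]}$. This map is Lipschitz for the intrinsic word metrics and boundedly finite-to-one. Comparing degrees of growth gives
\[ b-a\le\phi(b)-\phi(a)+O(1). \]
A quasi-inverse gives the reverse inequality. After a left translation and a bounded change, we may therefore assume $\phi(n)=n$.

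Enlarge $E'$ if necessary, and fix norms on $E_\R$ and $E'_\R$. If $m_1-m_2\in t^nE$, then $\Phi_n(m_1)-\Phi_n(m_2)\in(t')^nE'$, and
\begin{equation}\label{norms}
\big\|(t')^{-n}\big(\Phi_n(m_1)-\Phi_n(m_2)\big)\big\|\asymp\big\|t^{-n}(m_1-m_2)\big\|
\end{equation}
up to multiplicative and additive constants independent of $n$. For the upper bound, join $m_1t^n$ to $m_2t^n$ by a shortest word in generators of $E$, and apply $\Phi$. The image path has height $n+O(1)$. For the lower bound, do the same in $E'$ and apply a quasi-inverse.

The group $T\cap E$ spans $T_\R$. Restrict $\Phi_0-\Phi_0(0)$ to it, rescale domain and range by $1/N$, and pass to a subsequential limit as $N\to\infty$. This gives a bi-Lipschitz embedding $\Psi:T_\R\to E'_\R$.

Fix $n$. The function $\Phi_n-\Phi_0$ takes finitely many values on $M$, and $T\cap E\cap t^nE$ has finite index in $T\cap E$. So $\Psi$ is also the limit obtained from $\Phi_n$ on this subgroup. Thus $\Psi$ takes values in $(t')^nE'_\R$ and satisfies (\ref{norms}) with no additive error.

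The space $\bigcap_n(t')^nE'_\R$ is finite dimensional and $t'$-invariant, so it lies in $T'_\R$. Let $L:T_\R\to T'_\R$ be the derivative of $\Psi$ at a point of differentiability. Then
\[ \|(A')^nLv\|\asymp\|A^nv\|\qquad\text{uniformly in }n\in\Z\text{ and }v\in T_\R . \]
In particular $L$ is injective. By symmetry the dimensions agree, so $L$ is an isomorphism.

For $\lambda>0$ and $i\ge0$, the vectors with $\|A^nv\|=O(\lambda^nn^i)$ as $n\to+\infty$ form a subspace of dimension
\[ \sum_{|\zeta|<\lambda}\dim_{\mathbb C}\ker(A-\zeta)^{\dim T_\R}+\sum_{|\zeta|=\lambda}\dim_{\mathbb C}\ker(A-\zeta)^{i+1}. \]
These numbers agree for $A$ and $A'$, and they determine the absolute Jordan form. This proves necessity in Theorem \ref{classification}.

\subsection{Digit expansions}
For a subgroup $E$, put $M_{\le n}=\sum_{i\le n}t^iE$ and $M_{\ge n}=\sum_{i\ge n}t^iE$.

\begin{lemma}\label{window}
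For every sufficiently large $w$ there is a finitely generated subgroup $E$, generating $M$ as a module, such that
\[ E_\R=T_\R\oplus\bigoplus_{i=0}^wt^i\R^r\qquad\text{and}\qquad M_{\le0}\cap M_{\ge0}=E . \]
\end{lemma}
The proof is in the Appendix. We fix such an $E$, using the same $w$ for both groups.

The groups $tE/(E\cap tE)$ and $E/(E\cap tE)$ both have rank $r$. Choose sets of representatives $\mathcal U\subset tE$ and $\mathcal D\subset E$ for them, each containing $0$. The image of $E\cap tE$ is a lattice in $T_\R\oplus\bigoplus_{i=1}^wt^i\R^r$. So we can arrange that the images of $\mathcal U$ and $\mathcal D$ in $M_\R$ lie within bounded distance of $t^{w+1}\R^r$ and $t^0\R^r$ respectively.

By Lemma \ref{window}, $t^i\mathcal U$ is a set of representatives for $M_{\le i+1}/M_{\le i}$, and $t^i\mathcal D$ is one for $M_{\ge i}/M_{\ge i+1}$. It follows that for each $n$, every $m\in M$ has a unique finite expansion
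\begin{equation}\label{digits}
m=\sum_{i<n}t^id_i+t^ne+\sum_{i\ge n}t^iu_i,\qquad d_i\in\mathcal D,\quad e\in E,\quad u_i\in\mathcal U .
\end{equation}
Indeed, the $u_i$ are determined successively by $m$ modulo $M_{\le n}$, and the $d_i$ by $m$ modulo $M_{\ge n}$. The remainder lies in $M_{\le n}\cap M_{\ge n}=t^nE$.

We give $mt^n\in G$ the coordinates $(n;(d_i),e,(u_i))$. Right multiplication by an element of $E$ changes only $e$. Right multiplication by $t$ raises $n$ by one and replaces the pair $(e,u_n)$ by the pair $(d_n,e^*)$ determined by
\begin{equation}\label{carry}
e+u_n=d_n+te^* .
\end{equation}

If a homomorphism maps an abelian group onto a lattice with finite kernel, we call the order of the kernel divided by the covolume its \emph{density}, written $\delta$. Projection to $t^{w+1}\R^r$ and to $t^0\R^r$ identifies $\mathcal U$ and $\mathcal D$ with lattices in $\R^r$, counted with finite multiplicities. Density is multiplicative in exact sequences, so
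\[ \delta(E)\,\delta(\mathcal U)=\delta(E+tE)=\delta(tE)\,\delta(\mathcal D). \]
Since $\delta(tE)=\delta(E)/|\det A|$, we get
\begin{equation}\label{density}
\delta(\mathcal D)=|\det A|\,\delta(\mathcal U).
\end{equation}

\begin{lemma}\label{marriage}
Two lattices in $\R^r$, counted with finite multiplicities and of equal density, are related by a bijection with bounded displacement which takes $0$ to $0$.
\end{lemma}
This is well known. A proof is included in the Appendix.

\subsection{Proof of Theorem \ref{classification}}
It remains to prove sufficiency. Suppose that $A$ and $A'$ have the same absolute Jordan form. Each is the commuting product of an operator with positive eigenvalues and an operator whose powers are bounded in both directions. The two positive factors are conjugate. Hence there is an isomorphism $L_0:T_\R\to T'_\R$ such that the maps
\[ L_n=(A')^{-n}L_0A^n\qquad(n\in\Z) \]
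and their inverses are uniformly bounded. They satisfy $A'L_{n+1}=L_nA$.

Choose $\alpha>0$ with $\delta(\mathcal U)=\alpha^r\delta(\mathcal U')$. Since $|\det A|=|\det A'|$, equation (\ref{density}) gives $\delta(\mathcal D)=\alpha^r\delta(\mathcal D')$ as well. By Lemma \ref{marriage} there are bijections
\[ \beta_{\mathcal U}:\mathcal U\to\mathcal U',\qquad\beta_{\mathcal D}:\mathcal D\to\mathcal D', \]
which fix $0$ and are at bounded distance from multiplication by $\alpha$.

Let $\mathcal L_n:M_\R\to M'_\R$ be $L_n$ on $T_\R$ and multiplication by $\alpha$ on the free summand in (\ref{decomp}). Then $t'\mathcal L_{n+1}=\mathcal L_nt$. Choose maps $\beta_n:E\to E'$ at uniformly bounded distance from $\mathcal L_n$, and define
\[ \Phi\big(n;(d_i),e,(u_i)\big)=\big(n;(\beta_{\mathcal D}d_i),\,\beta_ne,\,(\beta_{\mathcal U}u_i)\big). \]

We check that $\Phi$ is Lipschitz. A generator in $E$ changes only $e$, by a bounded amount, so it changes $\beta_ne$ by a bounded amount. For the generator $t$, the $M'$-coordinates of $\Phi(gt)$ and $\Phi(g)$ differ by $(t')^n\theta$, where
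\[ \theta=\beta_{\mathcal D}d_n+t'\beta_{n+1}e^*-\beta_ne-\beta_{\mathcal U}u_n\ \in\ E'+t'E' . \]
The digits are within bounded distance of the free summand. So in $M'_\R$,
\[ \theta=\mathcal L_n(d_n+te^*-e-u_n)+O(1)=O(1) \]
by (\ref{carry}). The group $E'+t'E'$ is finitely generated, so $\theta$ ranges over a finite set. Thus $\dist(\Phi(gt),\Phi(g))$ is bounded.

The same construction with $L_n^{-1}$, $\alpha^{-1}$ and the inverse bijections gives a Lipschitz map $G'\to G$. Each composite preserves $n$ and all the digits, and changes $e$ by a bounded amount. Therefore $\Phi$ is a quasi-isometry. \qed

\section*{Appendix}

\begin{proof}[Proof of the claim after Definition \ref{admissible}]
Suppose that $\lambda m=0$, where $\lambda\in\Lambda$ has no zero on the unit torus. The Fourier coefficients of $1/\lambda$ are real and decay exponentially. Round each coefficient of $n/\lambda$ to a nearest integer. The result is an element $\mu_n\in\Lambda$ supported in a ball of radius $O(\log n)$. The element
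\[ n-\lambda\mu_n=\lambda(n/\lambda-\mu_n) \]
has bounded coefficients and is supported in a ball of radius $O(\log n)$. Since $nm=(n-\lambda\mu_n)m$, we get $|nm|=O(\log^{d+1}n)$. So $m\in T_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{window}]
Take a finitely generated subgroup that generates $M$ as a module. After translating and enlarging it, we obtain such a subgroup $E_0$ with $(E_0)_\R=T_\R\oplus\bigoplus_{i=0}^{w_0}t^i\R^r$. The kernel of $\Lambda\otimes E_0\to M$ is a finitely generated module. So as a group it is generated by relations supported on intervals of length at most some $c$.

For $c'\ge c$, put $E=\sum_{i=0}^{c'}t^iE_0$. It spans the required space, with $w=w_0+c'$. An element of $M_{\le0}\cap M_{\ge0}$ has a representative $\xi\in\Lambda\otimes E_0$ supported in degrees $\le c'$, and another representative $\xi'$ supported in degrees $\ge0$. Write $\xi'-\xi$ as a sum of the short relations. Let $\zeta$ be the sum of those that involve a degree greater than $c'$. Then $\zeta$ is supported in positive degrees, and $\xi'-\zeta$ is a representative supported in $[0,c']$. So the element lies in $E$.
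\end{proof}

\begin{proof}[Proof of Lemma \ref{marriage}]
Let $\delta$ be the common density. Subdividing fundamental parallelepipeds gives two partitions of $\R^r$ into cells of volume $1/\delta$. They are indexed by the points of the two lattices, with multiplicity, and each cell is within bounded distance of its point. Join two points when their cells meet. This bipartite graph is locally finite, and comparing volumes verifies Hall's condition on both sides. Hence it has a perfect matching. Changing the matching at two points makes it take $0$ to $0$.
\end{proof}

\end{document}
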